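\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}

\renewcommand{\a}{\alpha}
\renewcommand{\l}{\lambda}
\renewcommand{\L}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\vk}{\varkappa}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\GS}{\mathfrak S}
\newcommand{\GW}{\mathfrak W}
\newcommand{\GU}{\mathfrak U}
\newcommand{\GV}{\mathfrak V}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CJ}{\mathcal J}
\newcommand{\SC}{\mathsf C}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bh}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
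\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rtr}{tr_{reg}}
\DeclareMathOperator{\op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The second term for Hankel-type operators]
{The second term in the spectral asymptotics of Hankel-type operators
with discontinuous symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hankel operators, discontinuous symbols, Widom's formula, sharp remainder}
\subjclass[2020]{Primary 47G30; Secondary 45M05, 47B10, 47B35}

\begin{abstract}
The trace asymptotics for $d$-dimensional Hankel-type operators with discontinuous
symbols begins with a term of order $\a^{d-1}\log\a$. We find the next term, of order
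$\a^{d-1}$, and obtain a sharp remainder estimate for the eigenvalue counting function.
\end{abstract}

\maketitle

\section{Introduction}

Let $I_1,I_2$ be bounded intervals, and let $P$ be the projection in $L^2(\R)$ onto the
functions with Fourier transform supported in $\a I_2$. Then $(1-\chi_{I_1})P\chi_{I_1}$
is the simplest Hankel-type operator with jumps in both variables. H.~Landau and
H.~Widom \cite{LW} showed that as $\a\to\infty$ its singular values fill the interval
$(0,1/2)$ with a density of order $\log\a$. The next, constant, term is also known, see
D.~Slepian \cite{Sl} and E.~Basor and H.~Widom \cite{BW}.
This paper is concerned with the corresponding term in dimensions $d\ge2$.

For a symbol $a=a(\bx,\bxi)$ put
\[
(\op^l_\a(a)u)(\bx)=\Bigl(\frac{\a}{2\pi}\Bigr)^d\iint
e^{i\a(\bx-\by)\cdot\bxi}a(\bx,\bxi)u(\by)\,d\bxi\, d\by ,
\]
and define $\op_\a^r(a)$ by the same formula with $a(\by,\bxi)$. The superscript is
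dropped for symbols independent of $\bx$. Given bounded domains $\L,\Om\subset\R^d$, write
$X=\chi_\L$, $P=\op_\a(\chi_\Om)$, $A=\op^l_\a(a)$, and
\begin{equation}\label{H:eq}
G=(1-X)PAPX,\qquad H=H_\a(a)=G+G^*.
\end{equation}
The spectrum of $H$ is symmetric about zero, so we consider only even test functions $g$.
A.V.~Sobolev \cite[Theorem 1]{S0} proved that
\begin{equation}\label{old:eq}
\tr g(H_\a(a))=\CA(g)\,\a^{d-1}\log\a+o(\a^{d-1}\log\a),\qquad\a\to\infty,
\end{equation}
if $\L$ is $C^1$, $\Om$ is $C^3$, the symbol is compactly supported and sufficiently
smooth, and $t^{-2}g(t)$ is continuous. The coefficient $\CA(g)$ is recalled in
Section \ref{main:sect}.

The formula \eqref{old:eq} rests on the trace formula conjectured by H.~Widom \cite{W1}
and proved in \cite{S1}. That formula has since been extended to piecewise smooth domains
\cite{S3} and to test functions with H\"older singularities \cite{LSS,S4}. For $a=1$,
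S.~Fournais, M.D.~Larsen, R.~Seiringer and J.P.~Solovej \cite{FLSS} established it for all
sets of finite measure and finite perimeter, and A.~Kulikov and M.D.~Larsen \cite{KL}
treated very rough test functions when one of the sets is a union of parallelepipeds.
P.~Ma and D.~Zheng \cite{MZ} proved a version for Schr\"odinger operators, and they list
a remainder of surface order among the open questions. These extensions keep the
remainder $o(\a^{d-1}\log\a)$. As far as we know, the term of order $\a^{d-1}$ has been
available only for the quadratic test function, where the trace is an explicit integral
(see e.g.\ \cite{KL} for boxes), or when the variables separate (see the physics paper
\cite{SLMS} for balls).

Our aim is to prove that
\[
\tr g(H_\a(a))=\CA(g)\,\a^{d-1}\log\a+\CB(g)\,\a^{d-1}+o(\a^{d-1})
\]
and to calculate $\CB(g)$, see Theorem \ref{main:thm}. The domains may be, for example,
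piecewise $C^{1,\gamma}$ or convex. For the counting function we obtain the remainder
$O(\a^{d-1})$, see Theorem \ref{count:thm}. Theorem \ref{sharp:thm} shows that this
remainder is sharp, and that no improvement of \eqref{old:eq} is possible for general
$C^1$-domains.

As in Widom's work on the half-space \cite{W2}, the problem is reduced to operators on
straight lines. The new point is that this can be done with an error of order
$\a^{d-1-\delta}$, with $\delta>0$ independent of the degree of the test function. The
reason is that in the Fourier representation the half-space operators are bounded on
$L^p$ for $p\ne2$.

We denote by $\GS_p$ the Schatten classes, and write $\langle t\rangle=(1+|t|^2)^{1/2}$.
The letters $C$ and $\delta$ stand for positive constants independent of $\a$, which may
change from line to line.

\section{Main results}\label{main:sect}

\subsection{Definitions}
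Throughout, $d\ge2$, and $a$ is a symbol from the class used in \cite{S0} plus a constant:
\begin{equation}\label{sym:eq}
a-a_\infty\ \text{has compact support for some}\ a_\infty\in\mathbb C,\qquad
\max_{n,m\le d+2}\ \sup|\nabla_\bx^n\nabla_{\bxi}^m a|<\infty .
\end{equation}
Let $\L$ be a bounded Lipschitz domain with exterior unit normal $\bn$. For
a.e.\ $\by\in\p\L$ put
\[
\beta(\by,r)=\sup\Bigl\{\frac{|(\bx-\by)\cdot\bn(\by)|}{|\bx-\by|}:\
\bx\in\p\L,\ 0<|\bx-\by|\le r\Bigr\}.
\]
We call $\L$ \textsl{admissible} if for some $\gamma\in(0,1]$
\begin{equation}\label{adm:eq}
\int_{\p\L}\beta(\by,r)\,dS_\by\le Cr^\gamma,\qquad r>0 .
\end{equation}
A Lipschitz domain with finitely many $C^{1,\gamma}$-faces and Lipschitz edges is
admissible, since $\beta\le Cr^\gamma$ outside a set of area $O(r)$. So is every bounded
convex domain. Indeed, on the graph of a convex function $\Phi$ we have
$\beta\le r^{-1}\sum_{\bh\in\{\pm1\}^{d-1}}(\Phi(\,\cdot+r\bh)-\Phi)$, and the integral of
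this sum against a smooth cut-off is $O(r^2)$.

For $\bx\in\p\L$, $\bxi\in\p\Om$ let $\nu(\bx,\bxi)=|\bn(\bx)\cdot\bn(\bxi)|$, and define
\begin{gather*}
\GW_1(b)=\frac1{(2\pi)^{d-1}}\int_{\p\L}\int_{\p\Om}b\,\nu\,dS_{\bxi}\,dS_\bx,\qquad
\GU(g;b)=\frac1\pi\int_\R g\Bigl(\frac b{2\cosh\pi\theta}\Bigr)d\theta,\\
\GV(g;b)=-\frac1\pi\int_\R g\Bigl(\frac b{2\cosh\pi\theta}\Bigr)
\re\frac{\Gamma'}{\Gamma}\Bigl(\frac12+i\theta\Bigr)d\theta,\qquad
\CA(g)=\GW_1\bigl(\GU(g;|a|)\bigr).
\end{gather*}
The substitution $t=1/\cosh\pi\theta$ brings $\GU$ to the form given in \cite{S0}.

The second coefficient involves two families of operators in $L^2(\R)$. Let
$D=-i\,d/dt$ and $Q=\chi_{(0,\infty)}(D)$. Let $\CL_1$ be the set of pairs $(\bx,\bxi')$
with $\bx\in\p\L$, $\bxi'\perp\bn(\bx)$, equipped with the measure
$dm=(2\pi)^{1-d}d\bxi'dS_\bx$. To such a pair we attach
\[
E=\{t:\bxi'+t\bn(\bx)\in\Om\},\qquad c(t)=a(\bx,\bxi'+t\bn(\bx)),\qquad F=(1-Q)c\chi_EQ .
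\]
Similarly, $\CL_2$ is the set of pairs $(\bxi,\bx')$ with $\bxi\in\p\Om$,
$\bx'\perp\bn(\bxi)$, with $dm=(2\pi)^{1-d}d\bx'dS_{\bxi}$ and
\[
E=\{t:\bx'+t\bn(\bxi)\in\L\},\qquad c(t)=\overline{a(\bx'+t\bn(\bxi),\bxi)},\qquad
F=(1-\chi_E)QcQ\chi_E .
\]
In both cases we put $K=F+F^*$. By the area formula, almost every line meets the boundary
transversally in finitely many points $t_1<\dots<t_k$, the endpoints of $E$. Each $t_j$
determines a point of $\p\L\times\p\Om$, and if $b_j$ is the value of a function $b$ at
this point, then
\begin{equation}\label{area:eq}
\int_{\CL_1}\sum_jb_j\,dm=\int_{\CL_2}\sum_jb_j\,dm=\GW_1(b).
\end{equation}
For an even polynomial $g$ with $g(0)=0$ define
\begin{gather}
\rtr g(K)=\lim_{r\to0}\Bigl[\tr\bigl(\chi_{\{\dist(t,\p E)>r\}}\,g(K)\bigr)
+\log r\sum_j\GU(g;|c(t_j)|)\Bigr],\label{reg:eq}\\
\CB(g)=\int_{\CL_1\sqcup\CL_2}\rtr g(K)\,dm
+\GW_1\bigl(\GU(g;|a|)\log\nu+\GV(g;|a|)\bigr).\label{B:eq}
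\end{gather}
We show in Section \ref{coef:sect} that the limit exists and is integrable.

\subsection{Results}

\begin{thm}\label{main:thm}
Let $\L,\Om$ be admissible, and let $a$ satisfy \eqref{sym:eq}. Let $g$ be an even
function with $g(0)=0$, locally Lipschitz on $\R\setminus\{0\}$. Suppose that for small
$t\neq0$ it is $C^2$ and
\[
|g^{(j)}(t)|\le C|t|^{q-j},\qquad j=0,1,2,
\]
with some $q>1$; if $a\in C^\infty$, then any $q>0$ is allowed. Then there is a number
$\CB(g)$ such that
\begin{equation}\label{main:eq}
\tr g(H_\a(a))=\a^{d-1}\bigl(\CA(g)\log\a+\CB(g)+o(1)\bigr),\qquad\a\to\infty.
\end{equation}
If $g\in C^2(\R\setminus\{0\})$, then $o(1)$ can be replaced by $O(1/\log\a)$. If $g$ is
a polynomial, it can be replaced by $O(\a^{-\delta})$, and $\CB(g)$ is given by
\eqref{B:eq}.
\end{thm}

For general $g$ the coefficient $\CB(g)$ is obtained from \eqref{B:eq} by continuity, as
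explained in Section \ref{ext:sect}.

Let $n(\l;\a)$ be the number of eigenvalues of $H_\a(a)$ above $\l>0$, and let
\[
\CN(\l)=\frac1{\pi^2}\GW_1\Bigl(\cosh^{-1}\max\Bigl\{1,\frac{|a|}{2\l}\Bigr\}\Bigr).
\]

\begin{thm}\label{count:thm}
Let $\L,\Om$ and $a$ be as in Theorem \ref{main:thm}. If $\l>0$ and
$\CN(t)-\CN(\l)=O(|t-\l|)$ as $t\to\l$, then
\begin{equation}\label{count:eq}
n(\l;\a)=\CN(\l)\,\a^{d-1}\log\a+O(\a^{d-1}).
\end{equation}
For all other $\l>0$ the remainder is $O(\a^{d-1}\sqrt{\log\a})$.
\end{thm}

The condition on $\l$ holds almost everywhere, since $\CN$ is monotone, and it holds
whenever $\GW_1(\bigl||a|-2\l\bigr|^{-1/2})<\infty$. For $a=1$ we have $\|H\|\le1/2$, so
\eqref{count:eq} is true for every $\l>0$. For general symbols we do not know whether the
exceptional values of $\l$ really behave differently.

For $a=1$ the second term is elementary. Put
\[
l_j=\prod_{i\ne j}|t_i-t_j|^{(-1)^{i-j+1}} .
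\]
As in \eqref{area:eq}, these numbers define two functions on $\p\L\times\p\Om$, denoted
by $l_\Om$ (for $\CL_1$) and $l_\L$ (for $\CL_2$). For convex domains $l_\Om(\bx,\bxi)$ is
the length of the chord of $\Om$ through $\bxi$ parallel to $\bn(\bx)$, and
$l_\L(\bx,\bxi)$ is the length of the chord of $\L$ through $\bx$ parallel to $\bn(\bxi)$.

\begin{cor}\label{one:cor}
For $\L,\Om,g$ as in Theorem \ref{main:thm}, with any $q>0$,
\[
\tr g(H_\a(1))=\a^{d-1}\,\GW_1\bigl(\GU(g;1)\log(\a\,\nu\,l_\L l_\Om)+\GV(g;1)\bigr)
+o(\a^{d-1}).
\]
\end{cor}

\begin{rem}
Let $a=1$ and $T=XPX$. Then $G^*G=T-T^2$, so that $\tr f(T)=\frac12\tr g(H)$ for
$f(t)=g(\sqrt{t-t^2})$. The von Neumann entropy function and the R\'enyi entropy functions
of all finite positive orders have this form. Thus Corollary \ref{one:cor} gives the
area-law term of the entanglement entropies of the free Fermi gas, whose leading term was
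found in \cite{LSS}. As a check, for two unit balls we have $l_\L=l_\Om=2\nu$, and for
$d=3$ the corollary gives
$\tr H^2=\pi^{-2}\a^2(\log4\a-\Gamma'(1)-\frac12+o(1))$. Direct integration of the
squared kernel gives the same result.
\end{rem}

\begin{thm}\label{sharp:thm}
\textup{(i)} Let $\Om$ be the unit ball, let $a=1$ on $\Om\times\Om$, and let $g(t)=t^2$.
For every positive function $\e(\a)\to0$ there is a $C^1$-domain $\L$ for which the
remainder in \eqref{old:eq} is not $O(\e(\a)\a^{d-1}\log\a)$.

\textup{(ii)} Let $\L=\Om=(0,1)^d$ and $a=1$. Then for a.e.\ $\l\in(0,1/2)$ the bounded
function $\a^{1-d}n(\l;\a)-\CN(\l)\log\a$ has no limit as $\a\to\infty$.
\end{thm}

Theorems \ref{main:thm} and \ref{count:thm} are deduced from a uniform version of
\eqref{main:eq} for powers. From now on we write $\mu_\a(g)=\a^{1-d}\tr g(H_\a(a))$ and
assume that $\a\ge2$.

\begin{thm}\label{rat:thm}
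Let $\L,\Om$ and $a$ be as in Theorem \ref{main:thm}. Let $v(t)=t^2(t^2+z)^{-1}$ with
$z\in(0,1]$, or let $v(t)=t^2$ and $z=1$. Then there are numbers $\CB(v^n)$,
$n=1,2,\dots$, such that
\[
|\mu_\a(v^n)-\CA(v^n)\log\a-\CB(v^n)|\le(C/z)^{Cn}\a^{-\delta},
\]
where $C,\delta>0$ do not depend on $n,z,\a$. For $v(t)=t^2$ these numbers are given by
\eqref{B:eq}.
\end{thm}

\section{Auxiliary estimates}

Fix $t_*$ such that $\sup|a|\le t_*/2$ and $\|H\|\le t_*/2$ for all $\a$. Fix also an even
function $\zeta\in C_0^\infty(-2,2)$ such that $0\le\zeta\le1$, $\zeta=1$ on
$[-\frac12,\frac12]$, and
\begin{equation}\label{zeta:eq}
\int_0^\infty\bigl(\zeta(t)-\chi_{(0,1)}(t)\bigr)\frac{dt}t=0 .
\end{equation}

\subsection{Schatten norms}

\begin{prop}\label{Sp:prop}
Let $\L,\Om$ be bounded Lipschitz domains, and let $a$ satisfy \eqref{sym:eq}. Let $p=1$,
or let $p\in(0,1]$ and $a\in C^\infty$. Then
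\[
\|[A,X]\|^p_{\GS_p}+\|[A,P]\|_{\GS_p}^p\le C\a^{d-1},\qquad
\|(1-X)PX\|_{\GS_p}^p\le C\a^{d-1}\log\a .
\]
\end{prop}

See \cite[Section 4]{S2}. It follows that $\|H\|_{\GS_p}^p\le C\a^{d-1}\log\a$, and hence
\begin{equation}\label{apriori:eq}
|\mu_\a(g)|+|\CA(g)|\log\a\le C\log\a\sup_{0<t\le t_*}t^{-p}|g(t)| .
\end{equation}

\subsection{Geometry}
Let $\Pi_\by=\{\bx:(\bx-\by)\cdot\bn(\by)<0\}$. If $\beta(\by,R)\le\e<1$, then within
distance $R$ of $\by$ the two cones $\pm(\bx-\by)\cdot\bn(\by)>\e|\bx-\by|$ do not meet
$\p\L$. Therefore
\begin{equation}\label{cone:eq}
\bx\in\L\triangle\Pi_\by,\ \ |\bx-\by|\le R\quad\Longrightarrow\quad
|(\bx-\by)\cdot\bn(\by)|\le\e|\bx-\by| .
\end{equation}
Since $\p\L$ separates these cones, we also have
\begin{equation}\label{dist:eq}
\bigl|\dist(\bx,\p\L)-|(\bx-\by)\cdot\bn(\by)|\bigr|\le C_1\beta(\by,2|\bx-\by|)\,|\bx-\by| .
\end{equation}
For each line put $\s=\frac14\min\{1,t_2-t_1,\dots,t_k-t_{k-1}\}$, so that
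$k\le C\s^{-1}$. Let $\gamma$ be an exponent in \eqref{adm:eq} common to $\L$ and $\Om$,
and let $\vk=\gamma^2/4$.

\begin{lem}\label{lines:lem}
We have $\int k\s^{-\vk}d\bxi'\le C$ uniformly in $\bx\in\p\L$, and similarly on $\CL_2$.
\end{lem}

\begin{proof}
Let $k_r$ be the number of points $t_j$ having a neighbour within distance $r$. At the
corresponding point $\bxi\in\p\Om$ we have $\nu\le\beta(\bxi,r)$. By the area formula and
\eqref{adm:eq}, $\int k_r\,d\bxi'\le Cr^\gamma$. For $r,s\le1$ we have
$k\le Cs^{-1}+k_s$, and $k_r\ge1$ if $4\s<r$. Thus
\[
\int_{4\s<r}k\,d\bxi'\le C(s^{-1}r^\gamma+s^\gamma).
\]
For $s=r^{\gamma/2}$ this is $O(r^{2\vk})$. Now sum over dyadic values of $r$.
\end{proof}

\subsection{Kernels}
Let $Ju$ be the complex conjugate of
$(\a/2\pi)^{d/2}\int e^{-i\a\bx\cdot\bxi}u(\bx)d\bx$. The anti-unitary involution $J$
transforms $G$ into an operator of the form
\begin{equation}\label{second:eq}
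(1-P)XAXP,\qquad A=\op^r_\a(a),
\end{equation}
in which $\L,\Om$ are interchanged and the symbol is $\overline{a(\bxi,\bx)}$. We say that
$H=G+G^*$ is of the \textsl{first} or \textsl{second kind} according as $G$ has the form
\eqref{H:eq} or \eqref{second:eq}.

By the \textsl{Fourier representation centred at $\bx$} we mean the unitary map
$u\mapsto(\a/2\pi)^{d/2}\int e^{-i\a(\bz-\bx)\cdot\bxi}u(\bz)d\bz$. It sends the point mass
$\delta_\bx$ to the constant $(\a/2\pi)^{d/2}\one$. For $\bx\notin\p\L$ the operators
$X,P,A,A^*$ act boundedly on $\mathbb C\one+L^2$, with $X\one=\chi_\L(\bx)\one$, and
$H\delta_\bx\in L^2$ is the kernel $H(\,\cdot\,,\bx)$. Let
$\tau_\bh u=u(\,\cdot-\bh)$. Averaging over $\bh$ in a ball, we get
\begin{equation}\label{far:eq}
\|\chi_{\{|\bz-\bx|\ge\ell\}}u\|\le C\sup_{|\bh|\le1/(\a\ell)}\|(\tau_\bh-1)u\| ,
\end{equation}
where the cut-off on the left acts in the original variable $\bz$. Write
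$a(\bx+\bz,\bxi)=a_\infty+\int e^{i\bw\cdot\bz}a_\bw(\bxi)d\bw$. By \eqref{sym:eq},
$\|a_\bw\|_{C^1}\le C\langle\bw\rangle^{-d-2}$, and
\begin{equation}\label{freeze:eq}
\bigl(A-a(\bx,\cdot)\bigr)u=\int(\tau_{\bw/\a}-1)(a_\bw u)\,d\bw\quad\text{or}\quad
\int a_\bw(\tau_{\bw/\a}-1)u\,d\bw
\end{equation}
for the left or right quantisation respectively. This covers $A^*$ as well.

We call $b=b(\bxi)$ \textsl{elementary} if it is a product of a bounded number of factors,
each of which is $\chi_\Om$, $1-\chi_\Om$, or a function bounded in $C^1$ and constant
outside a fixed ball. For such functions
\begin{equation}\label{el:eq}
\|(\tau_\bh-1)b\|_{L^p}^p\le C|\bh|,\qquad 1\le p\le4 .
\end{equation}

\begin{lem}\label{ker:lem}
Let $0<\ell\le1$. Then
$\|\chi_{\{|\bz-\bx|\ge\ell\}}PAP\delta_\bx\|^2\le C\a^{d-1}\ell^{-1}$, and the same holds
for $A^*$. If $\dist(\bx,\p\L)\ge\ell$, then for $H$ of either kind
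\[
\|H\delta_\bx\|^2\le C\a^{d-1}\min\{\a,\ell^{-1}\}.
\]
This remains true if $\L$ is a half-space and $a$ is replaced by $a(\by,\cdot)$.
\end{lem}

\begin{proof}
In the products $PAP\one$ and $H\one$ replace, starting from the right, $A$ by
$a(\bx,\cdot)$, $A^*$ by $\overline{a(\bx,\cdot)}$, and $X$ by the number $\chi_\L(\bx)$.
At each step the factor being replaced acts on an elementary function. By
\eqref{far:eq}--\eqref{el:eq} the error is $O((\a\ell)^{-1/2})$ in $L^2$. In the end
$H\one$ becomes $0$, and $PAP\one$ becomes an elementary function, to which we apply
\eqref{far:eq}. The bound $\|H\one\|\le C$ is immediate.
\end{proof}

Introduce the cut-offs
\[
\phi_r(\bx)=\zeta\bigl(r^{-1}\dist(\bx,\p\L)\bigr),\qquad
\psi_\rho(\bxi)=1-\zeta\bigl(\rho^{-1}\dist(\bxi,\p\Om)\bigr),\qquad
\Psi_\rho=\op_\a(\psi_\rho).
\]

\begin{lem}\label{off:lem}
Let $H$ be of the first kind, $r,\rho\le1$ and $\a r\rho\ge64$. Then
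\[
\|\Psi_\rho H(1-\phi_r)\|^2_{\GS_2}\le C\a^{d-1}(\a r\rho)^{-1/2}.
\]
\end{lem}

\begin{proof}
We treat $G$; for $G^*$ interchange $X$ with $1-X$, and $A$ with $A^*$. Put
$s=r(\a r\rho)^{-1/2}\le r/8$, $Y_0=(1-X)(1-\phi_s)$ and $Y_1=X(1-\phi_r)$. By Lemma
\ref{ker:lem}, $\|\phi_sPAPY_1\|_{\GS_2}^2\le C\a^{d-1}s/r$. It remains to estimate
$\Psi_\rho Y_0PAPY_1$. Plancherel's theorem gives
\[
\|[f(\bx),\op_\a(b)]\|_{\GS_2}^2\le C\a^{d-2}\|\nabla f\|_{L^2}^2\|\nabla b\|_{L^2}^2 .
\]
The functions $Y_0,Y_1,\psi_\rho,\psi_\rho\chi_\Om$ are Lipschitz. Hence the commutator of
any two of the operators $Y_0,Y_1,\Psi_\rho,\Psi_\rho P,A$ has squared $\GS_2$-norm at most
$C\a^{d-2}(s\rho)^{-1}=C\a^{d-1}s/r$. In the case of $A$ one first expands the symbol in a
Fourier integral in $\bx$ or in $\bxi$. Modulo such commutators,
\[
\Psi_\rho Y_0PAPY_1\approx Y_0A(\Psi_\rho P)Y_1\approx Y_0Y_1A\Psi_\rho P=0 .\qedhere
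\]
\end{proof}

\subsection{Resolvents on a line}
All estimates for the operators $K$ are uniform with respect to the line. Up to terms
containing $[Q,c]$ or $[Q,\bar c]$, we have
\begin{equation}\label{K:eq}
K\approx\pm\bigl(c\,[Q,\chi_E]\,Y-\bar c\,[Q,\chi_E](1-Y)\bigr),\qquad
K^2\approx|c|^2S,\qquad S=-[Q,\chi_E]^2,
\end{equation}
where $Y=Q$ on $\CL_1$ and $Y=\chi_E$ on $\CL_2$.

\begin{lem}\label{res:lem}
For $0<z\le1$ the norm of $(K^2+z)^{-1}$ in $L^{4/3}(\R)$ and in $L^4(\R)$ is at most
$Cz^{-7}$.
\end{lem}

\begin{proof}
Let $p,p'$ range over $\{4/3,2,4\}$. We have $S=T(1-T)$ with
$T=Q\chi_EQ+(1-Q)\chi_E(1-Q)$. For $y>0$ let $\omega$ be the outer function with
$|\omega|^2=\chi_E+y$. On the range of $Q$ the inverse of $T+y$ is
$\omega^{-1}Q\bar\omega^{-1}$, so its norm in $L^p$ is at most $C/y$. The same argument
applies on the range of $1-Q$, and to $1-T+y$. The identity
\[
(S+y+y^2)^{-1}=(1+2y)^{-1}\bigl((T+y)^{-1}+(1-T+y)^{-1}\bigr)
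\]
now shows that $R(s)=(sS+z)^{-1}$ has norm at most $C/z$ in $L^p$ for all $s\ge0$.

Put $b=|c|^2$ and
\[
R_0=R(0)+\int_0^{\sup b}\chi_{\{b>s\}}R'(s)\,ds,\qquad\text{that is,}\qquad
(R_0f)(t)=\bigl(R(b(t))f\bigr)(t).
\]
Then $R_0$ has norm $O(z^{-2})$ in $L^p$, and $zR_0+bR_0S=1$. The kernel of $[Q,c]$ is
$O(\langle t\rangle^{-1}\langle t'\rangle^{-1})$, so this operator maps each $L^p$ to each
$L^{p'}$. The same is then true of $K^2-bS$, $[S,b]$ and $[R_0,b]$. Consequently
$R_0(K^2+z)=1+Z$, where $Z:L^p\to L^{p'}$ has norm $O(z^{-3})$. Combining this equality
with its adjoint, we get
\[
(K^2+z)^{-1}=R_0-ZR_0^*+Z(K^2+z)^{-1}Z^*.
\]
In the last term it suffices to use the $L^2$-bound for the resolvent.
\end{proof}

\section{Proof of Theorem \ref{rat:thm}}

In this section $g=v^n$. We write $g(t)=t^2h(t^2)$ and $W=h(H^2)H$, so that $g(H)=WH$. The
letter $\SC$ stands for any quantity of the form $(C/z)^{Cn}$. In Sections
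\ref{half:sect} and \ref{exist:sect} the constants $C,\delta$ are independent of $n$
and $z$.

\subsection{Reduction to a half-space}\label{half:sect}
Let $H$ be of either kind. For $\by\in\p\L$ denote by $H_\by,W_\by$ the operators obtained
by replacing $\L$ with $\Pi_\by$ and $a$ with $a(\by,\cdot)$. In the Fourier representation
centred at $\by$ the operator $H_\by$ acts on each line $\bxi'+\R\bn(\by)$ separately, with
$X,P,A$ turning into $Q,\chi_E,c$. Thus its fibres are the operators $K$. They come from
$\CL_1$ for $H_\a(a)$, and from $\CL_2$ for $JH_\a(a)J$.

\begin{lem}\label{comp:lem}
Fix $C_0\ge1$, and let $\e>0$ be sufficiently small. Suppose that $\beta(\by,R)\le\e$ with
some $R\le1$, and that $\ell=|(\bx-\by)\cdot\bn(\by)|$ satisfies $0<\ell\le\e R$ and
$|\bx-\by|\le C_0\ell$. Then
\[
\|(H-H_\by)\delta_\bx\|^2+\|(W-W_\by)\delta_\bx\|^2\le\SC\,\e^{\vk/2}\a^{d-1}\ell^{-1}.
\]
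\end{lem}

\begin{proof}
We use the Fourier representation centred at $\bx$, and write $N=\a\ell$, $\bn=\bn(\by)$,
$X_0=\chi_{\Pi_\by}$. Let $\tilde k(\bxi')=k(\bxi')+1$ in a large fixed ball and
$\tilde k=0$ outside it. By Lemma \ref{lines:lem}, $\int\tilde k^{1+\vk}d\bxi'\le C$.
Denote by $\tn f$ the least $M$ such that for a.e.\ $\bxi'$ and all $\bh\in\R^d$
\begin{gather*}
\|f(\bxi'+\,\cdot\,\bn)\|_{L^p(\R)}\le M\bigl(\tilde k(\bxi')/N\bigr)^{1/p},\quad
p=\tfrac43,\,4;\\
\|(\tau_\bh-1)f\|\le MN^{-1/2}(N|\bh|)^{1/4}.
\end{gather*}
The first condition then holds for $p=2$ too. In particular, $\|f\|\le CMN^{-1/2}$ and
$\|f\|_{L^4}\le CMN^{-1/4}$.

\emph{Step 1: the half-space operators are bounded in this norm.}
On each line $X_0$ is $Q$ conjugated by $e^{\pm iNt}$, and $X_0$ commutes with $\tau_\bh$.
So $X_0$ is bounded by M.~Riesz's theorem. Multiplication by an elementary function $b$ is
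bounded, since by \eqref{el:eq}
\[
\|[\tau_\bh,b]f\|\le C|\bh|^{1/4}\|f\|_{L^4}.
\]
The last estimate also holds with $H_\by^2$ in place of $b$. For
$R_\by=(H_\by^2+z)^{-1}$ we have $[\tau_\bh,R_\by]=-R_\by[\tau_\bh,H_\by^2]R_\by$. Together
with Lemma \ref{res:lem} this gives
\begin{equation}\label{bdd:eq}
\tn{H_\by f}\le C\tn f,\qquad\tn{R_\by f}\le Cz^{-8}\tn f .
\end{equation}

\emph{Step 2: the action on $\one$.}
Let $b$ be elementary, and let $b^\circ=(1-\zeta(4D/N))b$, where $D$ acts along the lines.
The variation of $b$ on a line is at most $C\tilde k$. Hence $|b^\circ|\le C$, and the
$L^1$-norm of $b^\circ$ on a line is at most $C\tilde k/N$. Moreover,
$\|(\tau_\bh-1)b^\circ\|^2\le C\min\{|\bh|,N^{-1}\}$. Thus $\tn{b^\circ}\le C$. In the
original variable $b$ and $b^\circ$ coincide on the set $|(\bz-\bx)\cdot\bn|\ge\ell/2$, so
\[
X_0b=\chi_{\Pi_\by}(\bx)\,b+\bigl(X_0-\chi_{\Pi_\by}(\bx)\bigr)b^\circ .
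\]
Therefore, when the factors of $H_\by$ are applied to $\one$ one after another, each
intermediate result has the form
\begin{equation}\label{state:eq}
u=b+f,\qquad b\ \text{elementary},\quad\tn f\le C.
\end{equation}
At the last step $b=0$, as in Lemma \ref{ker:lem}. Hence $\tn{H_\by\one}\le C$.

\emph{Step 3: replacing one factor.}
We claim that for $u$ of the form \eqref{state:eq}
\begin{equation}\label{one:eq}
\|(X-X_0)u\|^2+\|(A-a(\bx,\cdot))u\|^2\le C\e^{\vk/2}N^{-1},
\end{equation}
and similarly for $A^*$. By \eqref{freeze:eq} the second term is at most
$C\ell^{1/2}N^{-1}$, and $\ell\le\e$. By \eqref{cone:eq}, the set $\L\triangle\Pi_\by$ is
covered by the set $\{|\bz-\bx|\ge\ell\e^{-1/2}/2\}$ and the slab
$\{|(\bz-\by)\cdot\bn|\le\ell\e^{1/2}\}$. By \eqref{far:eq} the first set contributes at
most $C\e^{1/4}N^{-1}$. On the slab we may replace $u$ by $f_1=b^\circ+f$. On each line the
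slab corresponds to a frequency interval of length $2N\e^{1/2}$. By the H\"older and
Hausdorff--Young inequalities its contribution is at most
\[
C\int\min\bigl\{\|f_1\|_{L^2(\R)}^2,\ (N\e^{1/2})^{1/2}\|f_1\|^2_{L^{4/3}(\R)}\bigr\}d\bxi'
\le\frac CN\int\tilde k\min\bigl\{1,(\e^{1/2}\tilde k)^{1/2}\bigr\}d\bxi' .
\]
The last minimum does not exceed $(\e^{1/2}\tilde k)^\vk$, and \eqref{one:eq} follows.

\emph{Step 4: replacing all factors.}
Let $H'$ be the half-space operator with the symbol $a(\bx,\cdot)$. Steps 1 and 2 apply to
it. Replace the factors of $H$ by those of $H'$, starting from the right. By
\eqref{one:eq},
\[
\|(H-H')\one\|\le C\e^{\vk/4}N^{-1/2},\qquad\|(H-H')f\|\le C\e^{\vk/4}N^{-1/2}\tn f .
\]
The difference $H'-H_\by$ is the half-space operator with the symbol
$a(\bx,\cdot)-a(\by,\cdot)$, which is $O(\ell)$ in $C^1$. By Steps 1 and 2, both bounds
therefore hold with $H_\by$ in place of $H'$. Finally,
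\[
(W-W_\by)\one=h(H^2)(H-H_\by)\one+\bigl(h(H^2)-h(H_\by^2)\bigr)H_\by\one .
\]
By the resolvent identity, $h(H^2)-h(H_\by^2)$ is a sum of $O(n)$ terms
$B_1(H-H_\by)B_2$, where $\|B_1\|\le\SC$ and $B_2$ is a product of $O(n)$ factors $H_\by$
and $R_\by$. By \eqref{bdd:eq}, $\tn{B_2H_\by\one}\le\SC$. Since
$\delta_\bx=(\a/2\pi)^{d/2}\one$, the lemma follows.
\end{proof}

For an operator $M$ in $L^2(\R)$ put
$\tr_NM=\tr\bigl(\zeta(D/N)^{1/2}M\zeta(D/N)^{1/2}\bigr)$. A function of $\bxi$ and its
restriction to a line are denoted by the same letter.

\begin{lem}\label{int:lem}
Let $H$ be of either kind, and let $\CL$ be the corresponding set of lines. Let
$|\psi(\bxi)|\le1$, and let $r\ge\a^{-1}$ be sufficiently small. Then
\[
\a^{1-d}\tr\bigl(\phi_rW\op_\a(\psi)H\bigr)
=\int_\CL\tr_{\a r}\bigl(h(K^2)K\psi K\bigr)dm+O(\SC r^\delta\log\a).
\]
\end{lem}

\begin{proof}
The trace on the left equals
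$\int\phi_r(\bx)(\op_\a(\psi)H\delta_\bx,W\delta_\bx)\,d\bx$. Take a finite smooth
partition of unity near $\p\L$ such that near the support of each of its elements $\omega$
the boundary is a Lipschitz graph in some direction $\mathbf e$. There we write
$\bx=\by+s\,\mathbf e/(\mathbf e\cdot\bn(\by))$ with $\by\in\p\L$. Then
$s=(\bx-\by)\cdot\bn(\by)$ and $d\bx=ds\,dS_\by$. The quantities $|s|$, $|\bx-\by|$ and
$\dist(\bx,\p\L)$ are comparable, so only $|s|\le Cr$ contributes.

Put $R=r^{1/2}$ and $\e=r^{\gamma/4}$. If $\beta(\by,R)\le\e$, then
$\omega(\bx)\phi_r(\bx)=\omega(\by)\zeta(s/r)+O(\e)$ by \eqref{dist:eq}. By Lemmas
\ref{ker:lem} and \ref{comp:lem}, the integrand then differs from
\begin{equation}\label{model:eq}
\omega(\by)\zeta(s/r)\,(\op_\a(\psi)H_\by\delta_\bx,W_\by\delta_\bx)
\end{equation}
by at most $\SC\a^{d-1}\min\{\a,\e^{\vk/4}|s|^{-1}\}$. The remaining points $\by$ form a
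set of area $O(\e)$ by \eqref{adm:eq}. For them both expressions are bounded by
$\SC\a^{d-1}\min\{\a,|s|^{-1}\}$. So the total error is $O(\SC\a^{d-1}r^\delta\log\a)$.

With $e_s(t)=(2\pi)^{-1/2}e^{-i\a st}$, the scalar product in \eqref{model:eq} equals
\[
\a^d(2\pi)^{1-d}\int\bigl(\psi Ke_s,h(K^2)Ke_s\bigr)d\bxi'.
\]
Integrate in $s$ and $\by$, and sum over $\omega$.
\end{proof}

\subsection{Existence of the expansion}\label{exist:sect}
Let $H=H_\a(a)$. We have
\[
\tr g(H)=\tr(\phi_rW\Psi_\rho H)+\tr\bigl((1-\Psi_\rho)WH\bigr)
+\tr\bigl(W\Psi_\rho H(1-\phi_r)\bigr).
\]
Lemma \ref{int:lem} applies to the first term and, after conjugation by $J$, to the second
one (with $\psi=1$). The third term is estimated by Lemma \ref{off:lem} and the bound
$\|W\|_{\GS_2}^2\le\SC\a^{d-1}\log\a$. Thus, for small $r,\rho$ with $\a r\rho\ge64$,
\begin{equation}\label{split:eq}
\mu_\a(g)=U_1(\a r,\rho)+U_2(\a\rho)
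+O\bigl(\SC(r^\delta+\rho^\delta+(\a r\rho)^{-1/4})\log\a\bigr),
\end{equation}
where the functions
\[
U_1(N,\rho)=\int_{\CL_1}\tr_N\bigl(h(K^2)K\psi_\rho K\bigr)dm,\qquad
U_2(N)=\int_{\CL_2}\tr_Ng(K)\,dm
\]
do not involve $\a$.

Let $\a=e^L$, $r=\a^{-1/2}$, $\rho=\a^{-1/4}$ and $f(L)=\mu_\a(g)$. For $s,s'\in[0,1]$ use
\eqref{split:eq} with the parameters $\a e^{s+s'}$, $re^{-s-s'}$, $\rho e^{-s'}$:
\[
f(L+s+s')=U_1(\a r,\rho e^{-s'})+U_2(\a\rho e^s)+O(\SC e^{-\delta L}).
\]
The first term is independent of $s$, and the second of $s'$. Hence
\[
|f(L+s+s')-f(L+s)-f(L+s')+f(L)|\le\SC e^{-\delta L};
\]
for bounded $L$ this follows from \eqref{apriori:eq}. Summing a geometric series, we find
that $f(L+s)-f(L)=\Delta(s)+O(\SC e^{-\delta L})$ with some function $\Delta$. This
function is additive and bounded on $[0,1]$, so $\Delta(s)=A_gs$. Summing once more,
\begin{equation}\label{exist:eq}
\mu_\a(g)=A_g\log\a+B_g+O(\SC\a^{-\delta}).
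\end{equation}
It remains to identify the numbers $A_g$ and $B_g$.

\subsection{Polynomial functions, calculation of the coefficients}\label{coef:sect}
Here $g$ is an even polynomial with $g(0)=0$, and constants may depend on $g$. On each line
put $\eta_j(t)=\zeta((t-t_j)/\s)$, $j=1,\dots,k$, and $\eta_0=1-\sum_j\eta_j$. Let $\chi_j$
be the characteristic function of the half-line which coincides with $E$ near $t_j$. Let
$K_j$ be the operator $K$ with $\chi_j$ and $c(t_j)$ in place of $\chi_E$ and $c$. Denote
$\|Z\|_\CJ=\|\langle D\rangle^\e Z\langle D\rangle^\e\|_{\GS_1}$.

\begin{lem}\label{dec:lem}
If $\e=\e(g)\in(0,1/4)$ is sufficiently small, then
\[
g(K)=\sum_{j=1}^k\eta_jg(K_j)+Z,\qquad\|Z\|_\CJ+\|\eta_0K\|_\CJ\le Ck\s^{-\vk}.
\]
The same holds if $\s$ is replaced by a smaller number, or $\zeta$ by $\zeta^2$.
\end{lem}

\begin{proof}
Characteristic functions of half-lines are multipliers in the Sobolev space of order $1/4$.
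By interpolation and duality, the operators $Q,c,\eta_j,\chi_j,\chi_E$ therefore have norms
at most $Ck^{4\e}\le C\s^{-4\e}$ in the Sobolev spaces of order $\pm\e$. Multiplication by
any of them increases $\|\cdot\|_\CJ$ at most by this factor.

Call a continuous function \textsl{tame} if it differs by a constant from a function $u$
with $\|u\|_{L^1}+\|u'\|_{L^1}+\s\Var u'\le C$. The dyadic Littlewood--Paley pieces of $u$
satisfy $\|u_m\|_{L^1}\le C\min\{1,2^{-m},4^{-m}\s^{-1}\}$, $m\in\mathbb Z$. The operator
$[Q,u_m]$ involves only frequencies $O(2^m)$, and
$\|[Q,u_m]\|_{\GS_1}\le C2^m\|u_m\|_{L^1}$, see \cite[Chapter 6]{P}. Hence
$\|[Q,u]\|_\CJ\le C\s^{-2\e}$.

Write $Z_1\sim Z_2$ if $\|Z_1-Z_2\|_\CJ\le C\s^{-M\e}$, where $M$ depends only on the
degree of $g$. Tame functions commute with all the above operators in the sense of $\sim$.
If both $u$ and $u\chi$ are tame, where $\chi$ is the characteristic function of $E$ or of
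a half-line, then $u[Q,\chi]=[Q,u\chi]-[Q,u]\chi\sim0$. This applies to
$u=(c-c(t_j))\eta_j$. Since $\eta_j\chi_E=\eta_j\chi_j$, it follows from \eqref{K:eq} that
$\eta_jK\sim\eta_jK_j$, and hence $\eta_jg(K)\sim\eta_jg(K_j)$. Each of the functions
$\eta_0$, $\eta_0\chi_E$ is a sum of at most $k$ tame ones. So $\eta_0K$ and $\eta_0g(K)$
are sums of $O(k)$ terms $\sim0$. It remains to take $\e\le\vk/M$.
\end{proof}

The operators $K_j$ are diagonalised by the Mellin transform, as in \cite{LW}. Let $t_j=0$.
The operator $[Q,\chi_j]$ interchanges the two half-lines, and up to constant unimodular
factors its two blocks have the Carleman kernel $(2\pi)^{-1}(|t|+|t'|)^{-1}$. In the
variable $\log|t|$ this is the Fourier multiplier $(2\cosh\pi\theta)^{-1}$. Thus $g(K_j)$
preserves each half-line, and has there the kernel
\begin{equation}\label{mellin:eq}
(tt')^{-1/2}\kappa_j\Bigl(\log\frac t{t'}\Bigr),\qquad
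\kappa_j(u)=\frac1{2\pi}\int g\Bigl(\frac{|c(t_j)|}{2\cosh\pi\theta}\Bigr)e^{i\theta u}d\theta .
\end{equation}
Here $\kappa_j$ is an even Schwartz function, and $\kappa_j(u)=O(e^{-|u|/4})$. Write
$\GU_j=\GU(g;|c(t_j)|)=2\kappa_j(0)$ and $\GV_j=\GV(g;|c(t_j)|)$. For any bounded $\psi$
vanishing near $\p E$ we get
\begin{equation}\label{diag:eq}
\tr\psi g(K)=\tr\psi Z+\sum_j\GU_jI_j(\psi),\qquad
I_j(\psi)=\frac12\int\frac{\psi\,\eta_j}{|t-t_j|}\,dt .
\end{equation}
In view of \eqref{zeta:eq}, the limit \eqref{reg:eq} exists and
\begin{equation}\label{regZ:eq}
\rtr g(K)=\tr Z+\log\s\sum_j\GU_j .
\end{equation}
By Lemmas \ref{lines:lem} and \ref{dec:lem} this function is integrable. We now let
$\a\to\infty$ in \eqref{split:eq}, with $r=\a^{-1/2}$ and $\rho=\a^{-\e}$.

\smallskip
\emph{The term $U_1$.} If $\eta_0$ is built with $\s\rho$ in place of $\s$, then
$\psi_\rho=\psi_\rho\eta_0$. So for $N=\a r$ Lemma \ref{dec:lem} gives
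\[
\|\psi_\rho K(1-\zeta(D/N))\|_{\GS_1}\le Ck(\s\rho)^{-\vk}N^{-\e}\le Ck\s^{-\vk}\a^{-\e/4}.
\]
Therefore $U_1=\int_{\CL_1}\tr\psi_\rho g(K)\,dm+o(1)$, and we use \eqref{diag:eq}. Clearly
$\tr\psi_\rho Z\to\tr Z$, with the majorant $Ck\s^{-\vk}$. Let $\bxi_j\in\p\Om$ be the point
corresponding to $t_j$. Near $t_j$ the distance to $\p\Om$ is $\nu_j|t-t_j|(1+o(1))$, so
for a.e.\ line
\[
I_j(\psi_\rho)+\log\rho\to\log(\s\nu_j).
\]
To find a majorant, let $\s_j$ be the supremum of those $s\le1$ for which
$2C_1\beta(\bxi_j,2s)\le\nu_j$. The function $\psi_\rho\eta_j$ vanishes for
$|t-t_j|<\rho/2$, and by \eqref{dist:eq} it equals $1$ for
$4\rho/\nu_j<|t-t_j|<\s\s_j/2$. Hence
\[
|I_j(\psi_\rho)+\log\rho|\le\log\frac8{\s\s_j\nu_j}.
\]
The sum of these bounds over $j$ is integrable. For $\s$ this follows from Lemma
\ref{lines:lem}, and for $\nu_j$ from \eqref{area:eq}. For $\s_j$ note that
$\int\#\{j:\s_j<s\}\,dm\le Cs^\gamma$ by \eqref{adm:eq} and \eqref{area:eq}. By dominated
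convergence and \eqref{regZ:eq},
\begin{equation}\label{U1:eq}
U_1(\a r,\rho)=-\CA(g)\log\rho+\int_{\CL_1}\rtr g(K)\,dm
+\GW_1\bigl(\GU(g;|a|)\log\nu\bigr)+o(1).
\end{equation}

\emph{The term $U_2$.} Let $\check\zeta$ be the convolution kernel of $\zeta(D)$. The
operator $\zeta(D/N)\eta_j$ is trace class, and by \eqref{mellin:eq} and scaling
\begin{gather*}
\tr\bigl(\zeta(D/N)\eta_jg(K_j)\bigr)=2\int_0^\infty\zeta\Bigl(\frac t{N\s}\Bigr)\Phi(t)\frac{dt}t,\\
\Phi(t)=t\int_0^\infty y^{-1/2}\kappa_j(\log y)\,\check\zeta(t(y-1))\,dy .
\end{gather*}
We have $\Phi(t)=O(t^{3/4})$ as $t\to0$, and $\Phi(t)=\kappa_j(0)+O(t^{-1})$ as
$t\to\infty$. So this trace equals $\GU_j\log(N\s)+2\Phi_0+o(1)$ as $N\to\infty$, and for
all $N\ge1$ it differs from $\GU_j\log N$ by at most $C|\log\s|$. Here $\Phi_0$ is the
constant term in the expansion at $s=0$ of
\[
\int_0^\infty\Phi(t)t^{-s-1}dt=\int_0^\infty\check\zeta(t)t^{-s}dt\
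\int_0^\infty y^{-1/2}\kappa_j(\log y)|y-1|^{s-1}dy .
\]
By \eqref{zeta:eq} the first factor is
\[
\frac1{2\Gamma(s)\cos(\pi s/2)}\int_0^\infty\zeta(t)t^{s-1}dt=\frac{1+O(s^2)}{2s\Gamma(s)}.
\]
In the second one we substitute \eqref{mellin:eq} and use Euler's beta integral:
\begin{align*}
\int_0^\infty y^{-\frac12+i\theta}|y-1|^{s-1}dy
&=\mathrm B\bigl(\tfrac12+i\theta,s\bigr)+\mathrm B\bigl(\tfrac12-i\theta-s,s\bigr)\\
&=2\Gamma(s)\Bigl(1-s\re\frac{\Gamma'}\Gamma\bigl(\tfrac12+i\theta\bigr)
+O(s^2\langle\theta\rangle)\Bigr).
\end{align*}
This gives $2\Phi_0=\GV_j$. Since $\tr\zeta(D/N)Z\to\tr Z$, dominated convergence yields
\begin{equation}\label{U2:eq}
U_2(\a\rho)=\CA(g)\log(\a\rho)+\int_{\CL_2}\rtr g(K)\,dm+\GW_1\bigl(\GV(g;|a|)\bigr)+o(1).
\end{equation}

Adding \eqref{U1:eq} and \eqref{U2:eq}, we see that for polynomials the coefficients in
\eqref{exist:eq} are $A_g=\CA(g)$ and $B_g=\CB(g)$. For $v=t^2(t^2+z)^{-1}$ the equality
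$A_g=\CA(g)$ follows from \eqref{apriori:eq} on approximating $h$ uniformly by polynomials.
Theorem \ref{rat:thm} is proved.\qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{count:thm}}
We first show that $\CB(g)$ is controlled by the variation of $g$.

\begin{lem}\label{ssf:lem}
For all even polynomials $g$ with $g(0)=0$ we have
$|\CB(g)|\le C\int_0^{t_*}|g'(t)|t^{-2}dt$, with $C$ independent of $g$.
\end{lem}

\begin{proof}
For the terms containing $\GU$ and $\GV$ this is clear. To estimate $\rtr g(K)$, map each
interval $\Delta_j=(t_j-\s,t_j+\s)$ onto $\R$ by
$u=\operatorname{sign}(t-t_j)\log(\s/|t-t_j|)$. This identifies $L^2(\Delta_j)$ unitarily
with $L^2(\R)$. Let $B_j$ be the Fourier multiplier
$m_j(\theta)=|c(t_j)|^2(2\cosh\pi\theta)^{-2}$ in the variable $u$, and let
$B=\bigoplus_jB_j\oplus0$. Let $w=\langle u\rangle$ on each $\Delta_j$, and $w=1$
elsewhere. We claim that
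\begin{equation}\label{V:eq}
V=w(K^2-B)w\quad\text{satisfies}\quad\|V\|_{\GS_1}\le Ck\s^{-\vk}.
\end{equation}
Indeed, Lemma \ref{dec:lem} with $\zeta^2$ in place of $\zeta$, and the commutation of
$\eta_j$ with $K_j$ used in its proof, give $K^2=\sum_j\eta_jK_j^2\eta_j+Z_1$, where
$\|Z_1\|_\CJ\le Ck\s^{-\vk}$. The norms $\|w-1\|_{L^p}$, $p<\infty$, are bounded uniformly
in the line, so $\|w\langle D\rangle^{-\e}\|\le C$ by the Sobolev embedding. Next, by
\eqref{mellin:eq}, in the logarithmic variable $\eta_jK_j^2\eta_j-B_j$ is a sum of a fixed
number of terms of two types. The first type is a convolution with a Schwartz function,
multiplied on both sides by bounded functions, one of which has compact support. The second
type is a Hankel operator with a Schwartz kernel. Both remain trace class after
multiplication by $\langle u\rangle$ on both sides. This proves \eqref{V:eq}.

Write $g(t)=f(t^2)$. On $\Delta_j$ the kernel of $f(B)$ has the diagonal value
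$\GU_j/(2|t-t_j|)$. Hence
\[
\rtr g(K)-\log\s\sum_j\GU_j=\tr\bigl(f(K^2)-f(B)\bigr)=\int_0^{t_*^2}f'(s)\,\Xi(s)\,ds,
\]
by Krein's trace formula \cite[Chapter 8]{Y}. Here $\pi\Xi(s)$ is the limit as
$y\downarrow0$ of $\arg\det\bigl(1+Vw^{-1}(B-s-iy)^{-1}w^{-1}\bigr)$, the argument being
normalised to vanish at $y=\infty$. By Lemma \ref{lines:lem} it suffices to prove that
\begin{equation}\label{Xi:eq}
|\Xi(s)|\le C\bigl(k+s^{-1}\|V\|_{\GS_1}\bigr),\qquad s>0.
\end{equation}

Let $\theta_j\ge0$ solve $m_j(\theta_j)=s$; put $\theta_j=0$ if there is no solution. Since
$\log\cosh$ is superadditive on $[0,\infty)$,
\[
|m_j(\theta)-s|\ge s\tanh^2\pi(|\theta|-\theta_j).
\]
For $\varphi\in L^2$ the Fourier transform of $w^{-1}\varphi|_{\Delta_j}$ in the variable
$u$ has one derivative in $L^2$. Let $Y$ be the orthogonal projection onto those $\varphi$
for which it vanishes at $\pm\theta_j$ for all $j$. Then $1-Y$ has rank at most $2k$, and by
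Hardy's inequality
\[
\|Yw^{-1}(B-s-iy)^{-1}w^{-1}Y\|\le M:=Cs^{-1},\qquad y>0.
\]
Let $V_1$ be obtained from $YVY$ by discarding the eigenvalues of modulus greater than
$(2M)^{-1}$. For $V_1$ the logarithm of the determinant is given by the power series for all
$y>0$, and its modulus is at most $2M\|V\|_{\GS_1}$. The rank of $V-V_1$ is at most
$4k+2M\|V\|_{\GS_1}$, and a self-adjoint perturbation of rank one changes the argument by at
most $\pi$. This proves \eqref{Xi:eq}.
\end{proof}

The rest of the proof follows Freud's method of one-sided approximation, see
\cite[Chapter VII]{Ko}. We may assume that $\l\le t_*/2$. The constants below are locally
uniform in $\l>0$. Consider
\[
f(t)=t^{-4}\chi_{\{|t|>\l\}},\qquad e_n(t)=n^{-1}+\bigl(1+n\bigl||t|-\l\bigr|\bigr)^{-2}
\]
as periodic functions of $\vartheta$, where $t=t_*\cos\vartheta$. Let $\mathsf J_n$ be the
Jackson kernel, i.e.\ $(\sin(n\vartheta/2)/\sin(\vartheta/2))^4$ normalised to have integral
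one. Since $\mathsf J_n\le Cn(1+n|\vartheta|)^{-4}$ on $[-\pi,\pi]$, we have
$|f*\mathsf J_n-f|\le Ce_n$ and $C^{-1}e_n\le e_n*\mathsf J_n\le Ce_n$. So for large $C_2$
the functions $g_\pm=t^4\,\bigl((f\pm C_2e_n)*\mathsf J_n\bigr)$ are even polynomials in $t$
of degree $O(n)$, and
\[
g_-\le\chi_{\{|t|>\l\}}\le g_+,\qquad g_+-g_-\le Ct^4e_n\qquad\text{on }[-t_*,t_*].
\]
The functions $t^{-4}g_\pm$ are bounded and have bounded variation, uniformly in $n$. Hence
$\CB(g_\pm)=O(1)$ by Lemma \ref{ssf:lem}, and the coefficients of $g_\pm$ are $O(C^n)$. Take
$n=1+[c_0\log\a]$ with a small $c_0>0$. Then Theorem \ref{rat:thm} gives
$\mu_\a(g_\pm)=\CA(g_\pm)\log\a+O(1)$. Since $\CA(g)=2\int_0^\infty g\,|d\CN|$, the
remainder $r_\a(\l)=\a^{1-d}n(\l;\a)-\CN(\l)\log\a$ satisfies
\[
|r_\a(\l)|\le C+C\log\a\int_0^{t_*}t^4e_n(t)\,|d\CN(t)| .
\]
Splitting the integral dyadically in $|t-\l|$, we obtain
\begin{equation}\label{max:eq}
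|r_\a(\l)|\le C\bigl(1+\CN^*(\l)\bigr),\qquad
\CN^*(\l)=\sup_{t\ge\l/2}\frac{|\CN(t)-\CN(\l)|}{|t-\l|}.
\end{equation}
This proves \eqref{count:eq}. For arbitrary $\l$ the integral is $O(n^{-1/2})$, because
$\CN$ is locally H\"older with exponent $1/2$.\qed

\subsection{Proof of Theorem \ref{main:thm}}\label{ext:sect}
Polynomials are covered by Theorem \ref{rat:thm}. Put $L=\log\a$ and
$\mathcal R_L(g)=\mu_\a(g)-\CA(g)L$. Fix $p<q$ for which \eqref{apriori:eq} holds.

Suppose first that $g\in C^2(\R\setminus\{0\})$, and normalise it so that
\[
\|g\|_{(q)}:=\max_{j\le2}\ \sup_{0<t\le2t_*}t^{j-q}|g^{(j)}(t)|=1 .
\]
Using a dyadic partition of unity, write $g=\sum_{j\ge0}g_j$ on $[-t_*,t_*]$, where $|t|$ is
comparable with $2^{-j}$ on the support of $g_j$. Then $g_j=v_jf_j(v_j)$, where
$v_j=t^2(t^2+4^{-j})^{-1}$ and $\|f_j\|_{C^2[0,1]}\le C2^{-jq}$. Let $n=[c_0L/(j+1)]$. By
Jackson's theorem there is a polynomial $\tilde f_j$ of degree less than $n$ (zero if
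$n=0$) such that $|f_j-\tilde f_j|\le C2^{-jq}(n+1)^{-2}$ on $[0,1]$. Its coefficients are
$O(C^n2^{-jq})$. Apply Theorem \ref{rat:thm} to $v_j\tilde f_j(v_j)$. Apply
\eqref{apriori:eq} to the rest of $g_j$, noting that $v_j\le|2^jt|^p$. If $c_0$ is small,
then for $L\le L'\le2L$
\[
|\mathcal R_{L'}(g_j)-\mathcal R_L(g_j)|\le C2^{-jq}e^{-\delta L/2}+C2^{-j(q-p)}(j+1)^2L^{-1}.
\]
Summation over $j$ gives $|\mathcal R_{L'}(g)-\mathcal R_L(g)|\le CL^{-1}$. Therefore the
limit $\CB(g)=\lim\mathcal R_L(g)$ exists, and
\[
|\mathcal R_L(g)-\CB(g)|\le CL^{-1}\|g\|_{(q)},\qquad|\CB(g)|\le C\|g\|_{(q)} .
\]
If $p<q'<\min\{q,2\}$, then $g$ is a limit of even polynomials in the norm
$\|\cdot\|_{(q')}$: cut it off near zero and approximate in $C^2$. So $\CB(g)$ is a limit of
values of \eqref{B:eq}.

It remains to consider a locally Lipschitz $g$ vanishing near zero. Then
$\mathcal R_L(g)=2\int_0^{t_*}g'(\l)r_\a(\l)d\l$. The function $\CN$ is locally absolutely
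continuous, and
\[
|\CN'(\l)|\le C\l^{-1}\GW_1\bigl(\bigl||a|-2\l\bigr|^{-1/2}\bigr).
\]
By Minkowski's inequality $\CN'\in L^{3/2}_{\rm loc}(0,\infty)$, and by the
Hardy--Littlewood maximal theorem $\CN^*\in L^1_{\rm loc}(0,\infty)$. Let $\tilde g_m$ be
even mollifications of $g$, so that $\tilde g_m'\to g'$ boundedly a.e.\ on $[0,t_*]$. By
\eqref{max:eq}, $\mathcal R_L(\tilde g_m)\to\mathcal R_L(g)$ uniformly in $L$. Hence
$\mathcal R_L(g)$ converges to $\CB(g)=\lim\CB(\tilde g_m)$.\qed

\subsection{Proof of Corollary \ref{one:cor}}
In view of the approximations just described, we may assume that $g$ is a polynomial. Note
that $|\log l_j|\le C|\log\s|$, since $\log l_j$ consists of two alternating sums with
monotone terms. By \eqref{B:eq} and \eqref{area:eq} it suffices to show that for $c=1$
\begin{equation}\label{lj:eq}
\rtr g(K)=\GU(g;1)\sum_j\log l_j .
\end{equation}
Here $K^2=-[Q,\chi_E]^2$ on both sets of lines. We use the known reduction of several
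intervals to one half-line, cf.\ \cite{CH}. Let
\[
\omega(t)=-\prod_{i=1}^{k/2}\frac{t-t_{2i-1}}{t-t_{2i}}=-1+\sum_i\frac{r_i}{t_{2i}-t},\qquad
\varphi_i(t)=\frac{\sqrt{r_i}}{t_{2i}-t}.
\]
Then $r_i>0$, $E=\{\omega>0\}$, and
$\sum_i\varphi_i(t)\varphi_i(t')=(\omega(t)-\omega(t'))/(t-t')$. So, as $t$ runs through the
$k/2$ preimages of a point, the vectors $(\varphi_i(t)\omega'(t)^{-1/2})_i$ form an
orthonormal basis. This means that the map $(f_i)\mapsto\sum_i\varphi_i\,f_i\circ\omega$ from
$L^2(\R)^{k/2}$ to $L^2(\R)$ is unitary. It takes $\chi_{(0,\infty)}$ to $\chi_E$. It takes
$Q$ to $Q$, because $\omega$ preserves the upper and lower half-planes. By
\eqref{mellin:eq}, the kernel of $g(K)$ has the diagonal value
$\frac12\GU(g;1)\,\omega'/|\omega|$. The function $\log|\omega|$ is monotone and changes
sign between consecutive points $t_j$ of the circle $\R\cup\{\infty\}$, and
\[
\bigl|\log|\omega(t_j\pm r)|\bigr|=\log(l_j/r)+o(1),\qquad r\to0.
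\]
Integration now gives \eqref{lj:eq}.\qed

\subsection{Proof of Theorem \ref{sharp:thm}}
(i) For domains $\L$ inside the unit ball, $\CA(g)=c_d|\p\L|$ with $c_d>0$. Start with a
smooth domain $\L_0\Subset\Om$ whose boundary has a flat piece. Choose disjoint discs in
this piece and non-zero smooth functions $\eta_m$, $|\eta_m|\le1$, supported in them. Let
$\L_m$ be obtained from $\L_{m-1}$ by replacing the $m$-th disc with the graph of
$(mN_m)^{-1}\eta_m\sin(N_mx_1)$. For all large $N_m$ the slope of this graph is at most
$2/m$, and the area increases by at least some $\Delta_m>0$ independent of $N_m$. So for
large $N_m$ the domains converge to a $C^1$-domain $\L$, and
$|\p\L|\ge|\p\L_{m-1}|+\Delta_m$.

Once $\L_{m-1}$ is fixed, use \eqref{old:eq} to choose $\a_m>m$ such that
$\e(\a_m)\le\Delta_m/m$ and, for the domain $\L_{m-1}$,
\[
\mu_{\a_m}(g)<c_d\bigl(|\p\L_{m-1}|+\Delta_m/2\bigr)\log\a_m .
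\]
For fixed $\a$ the trace $\tr H^2$ depends continuously on $\chi_\L\in L^1$. So if
$N_m,N_{m+1},\dots$ are large enough, the same upper bound holds for the domain $\L$. At
$\a=\a_m$ the remainder in \eqref{old:eq} then has modulus at least
$\frac12c_d\,m\,\e(\a)\a^{d-1}\log\a$.

(ii) The operator $T=XPX$ is the $d$-th tensor power of its one-dimensional counterpart
$T_1$, and $n(\l;\a)$ is the number of eigenvalues of $T$ in $I=(\tau,1-\tau)$, where
$\tau(1-\tau)=\l^2$, $\tau<1/2$. We have $\tr T_1=\a/2\pi$ and
$\tr(T_1-T_1^2)=O(\log\a)$, see \cite{LW}. Hence $T_1$ has $\a/2\pi+O(\a^{1/3})$ eigenvalues
above $1-\a^{-1/4}$, it has $O(\a^{1/3})$ eigenvalues in $I'=(\tau,1-\a^{-1/4}]$, and
$O(\log\a)$ eigenvalues in each compact subset of $(0,1)$.

If $\a$ is large and a product of $d$ eigenvalues lies in $I$, then all factors exceed
$\tau$ and at least one lies in $I'$. The number of such products with two or more factors
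in $I'$ is $O(\a^{d-4/3})$. Therefore, if $T_1$ has no eigenvalues within distance
$2d\a^{-1/4}$ of $\p I$, then
\[
n(\l;\a)=d\,(\a/2\pi)^{d-1}\bigl(n_1(\a)+o(1)\bigr),
\]
where $n_1(\a)$ is the number of eigenvalues of $T_1$ in $I$. By the Borel--Cantelli lemma,
for a.e.\ $\tau$ this holds for $\a=m^8$ and all large integers $m$. If the limit in (ii)
existed, the integers $n_1(m^8)$ would tend to infinity with increments tending to zero.
This is impossible.\qed

\begin{thebibliography}{99}

\bibitem{BW} E.~Basor and H.~Widom, \emph{Toeplitz and Wiener--Hopf determinants with
piecewise continuous symbols}, J. Funct. Anal. \textbf{50} (1983), 387--413.

\bibitem{CH} H.~Casini and M.~Huerta, \emph{Reduced density matrix and internal dynamics for
multicomponent regions}, Class. Quantum Grav. \textbf{26} (2009), 185005.

\bibitem{FLSS} S.~Fournais, M.D.~Larsen, R.~Seiringer and J.P.~Solovej, \emph{The Widom
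conjecture with optimal regularity assumptions}, in: M.D.~Larsen, \emph{Spectral estimates
for Wiener--Hopf operators with applications to area laws}, PhD thesis, University of
Copenhagen, 2026, Chapter 3.

\bibitem{Ko} J.~Korevaar, \emph{Tauberian theory. A century of developments}, Springer, 2004.

\bibitem{KL} A.~Kulikov and M.D.~Larsen, \emph{Sharp estimates for eigenvalues of
localization operators with applications to area laws}, arXiv:2603.23832.

\bibitem{LW} H.J.~Landau and H.~Widom, \emph{Eigenvalue distribution of time and frequency
limiting}, J. Math. Anal. Appl. \textbf{77} (1980), 469--481.

\bibitem{LSS} H.~Leschke, A.V.~Sobolev and W.~Spitzer, \emph{Scaling of R\'enyi entanglement
entropies of the free Fermi-gas ground state: a rigorous proof}, Phys. Rev. Lett.
\textbf{112} (2014), 160403.

\bibitem{MZ} P.~Ma and D.~Zheng, \emph{Widom asymptotics for spatial compressions of
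Schr\"odinger spectral projections}, arXiv:2610.29076.

\bibitem{P} V.V.~Peller, \emph{Hankel operators and their applications}, Springer, 2003.

\bibitem{Sl} D.~Slepian, \emph{Some asymptotic expansions for prolate spheroidal wave
functions}, J. Math. and Phys. \textbf{44} (1965), 99--140.

\bibitem{SLMS} N.R.~Smith, P.~Le Doussal, S.N.~Majumdar and G.~Schehr, \emph{Counting
statistics for noninteracting fermions in a $d$-dimensional potential}, Phys. Rev. E
\textbf{103} (2021), L030105.

\bibitem{S0} A.V.~Sobolev, \emph{On Hankel-type operators with discontinuous symbols in
higher dimensions}, Bull. Lond. Math. Soc. \textbf{44} (2012), 496--502; arXiv:1106.0131.

\bibitem{S1} A.V.~Sobolev, \emph{Pseudo-differential operators with discontinuous symbols:
Widom's conjecture}, Mem. Amer. Math. Soc. \textbf{222} (2013), no. 1043.

\bibitem{S2} A.V.~Sobolev, \emph{On the Schatten--von Neumann properties of some
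pseudo-differential operators}, J. Funct. Anal. \textbf{266} (2014), 5886--5911.

\bibitem{S3} A.V.~Sobolev, \emph{Wiener--Hopf operators in higher dimensions: the Widom
conjecture for piece-wise smooth domains}, Integral Equations Operator Theory \textbf{81}
(2015), 435--449.

\bibitem{S4} A.V.~Sobolev, \emph{Functions of self-adjoint operators in ideals of compact
operators}, J. Lond. Math. Soc. \textbf{95} (2017), 157--176.

\bibitem{W1} H.~Widom, \emph{On a class of integral operators with discontinuous symbol},
Toeplitz Centennial, Birkh\"auser, 1982, 477--500.

\bibitem{W2} H.~Widom, \emph{On a class of integral operators on a half-space with
discontinuous symbol}, J. Funct. Anal. \textbf{88} (1990), 166--193.

\bibitem{Y} D.R.~Yafaev, \emph{Mathematical scattering theory. General theory}, Amer. Math.
Soc., 1992.

\end{thebibliography}

\end{document}
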